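# Logarithmic bounds on the radius of spatial analyticity and on Sobolev norms for nonlinear Schrödinger equations on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional nonlinear Schrödinger equation with a polynomial nonlinearity made of quintic and higher terms, with arbitrary signs. For every solution that stays bounded in $H^1$, we prove that the radius of analyticity satisfies $\sigma(T)\gtrsim(\log T)^{-\gamma}$ and that higher Sobolev norms grow at most like a power of $\log T$. We also show that every such solution, however rough, approaches a bounded subset of a Gevrey class. No smallness, scattering or integrability is assumed. The main ingredient is that long time averages of the interaction Morawetz functional are almost monotone, even for focusing equations.

## 1. Introduction

### 1.1. Setting of the problem and main results

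We study the initial value problem

$$
i\partial_tu+\partial_x^2u=f(|u|^2)u,\qquad u(0)=u_0,\qquad x\in\mathbb R,\tag{NLS}
$$

where $f$ is a real polynomial with $f(0)=f'(0)=0$. We write $p=2\deg f+1\ge5$ for the degree of the nonlinearity. Our only assumption on the solution is

$$
u\in C([0,T];H^1(\mathbb R)),\qquad \sup_{0\le t\le T}\|u(t)\|_{H^1}\le A.\tag{1.1}
$$

If the leading coefficient of $f$ is positive, conservation of mass and energy gives (1.1) for all data, with $A$ independent of $T$. This covers the defocusing powers. It also covers equations such as $f(r)=r^3-r^2$, which have solitary waves and hence solutions that do not scatter.

Analyticity in the strip $|\operatorname{Im}x|<\sigma$ is measured by the norm

$$
\|v\|_{G^{\sigma,1}}=\|e^{\sigma|\xi|}(1+\xi^2)^{1/2}\widehat v\|_{L^2}.
$$

The question is how fast the width $\sigma(T)$ of the strip can shrink. Algebraic lower bounds go back to Bona, Grujić and Kalisch [4] for generalized KdV equations. Most later work follows the almost conservation scheme of Selberg and da Silva [17]. For defocusing Schrödinger equations, Tesfahun [23] and Ahn, Kim and Seo [1] obtained $T^{-1}$. Getachew and Belayneh [11] obtained $T^{-4/5}$ for $p=3$ and $T^{-2/3}$ for $p>3$. Baldasso and Correia [2], whose paper is our starting point, reached $T^{-1/2-\epsilon}$ through nonlinear smoothing estimates. In an integrable periodic setting there is a bound independent of time [14].

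A companion problem, studied since Bourgain [5] and Staffilani [21], is to bound $\|u(t)\|_{H^s}$ for $s>1$. For defocusing powers on the line these norms are bounded, because solutions scatter [10, 15]. Without scattering or integrability, the published bounds we know of are powers of $t$; see [3, 20] for one-dimensional results. Logarithmic bounds are known for *linear* equations on the circle with analytic time-dependent potentials [6, 24].

We obtain logarithmic bounds in both problems. Below, $\gamma$ depends only on $p$, and no constant depends on $T\ge1$.

**Theorem 1.1.** *Let $u$ solve (NLS) and satisfy (1.1), and let $u_0\in G^{\sigma_0,1}$ for some $\sigma_0>0$. Then*

$$
\sup_{0\le t\le T}\|u(t)\|_{G^{\sigma(T),1}}\le C,\qquad \sigma(T)=c\,[\log(2+T)]^{-\gamma},
$$

*where $C=C(f,A)$ and $c=c(f,A,\sigma_0,\|u_0\|_{G^{\sigma_0,1}})>0$.*

**Theorem 1.2.** *Let $u$ solve (NLS) and satisfy (1.1), and let $u_0\in H^s$ for some $s>1$. Then*

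$$
\sup_{0\le t\le T}\|u(t)\|_{H^s}\le C(f,A,s)\Big(\|u_0\|_{H^s}+[\log(2+T)]^{\gamma s}\Big).
$$

Both results come from a smoothing effect at the level of the energy space.

**Theorem 1.3.** *Let $u$ solve (NLS) and satisfy (1.1) for every $T$, with the same $A$. Then $u=u_{\rm reg}+u_{\rm rem}$, where, with $C=C(f,A)$,*

$$
\sup_{t\ge0}\|\partial_x^lu_{\rm reg}(t)\|_{L^\infty}\le C^{l+1}(l!)^{\gamma}\qquad(l\ge0),
$$

$$
\|u_{\rm rem}\|_{L^{36}([0,\infty);L^\infty)}\le C,\qquad \lim_{t\to\infty}\|u_{\rm rem}(t)\|_{L^\infty}=0 .
$$

**Remark 1.4.** In particular, every locally uniform limit of translates $u(t_n,\cdot+x_n)$ with $t_n\to\infty$ is Gevrey regular. This regularity would be a consequence of soliton resolution. Tao [22] proved asymptotic smoothness of the non-radiative part for radial solutions of the three-dimensional cubic equation. His argument uses integrable dispersive decay, which is not available on the line.

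**Remark 1.5.** Theorem 1.3 fails for $f(r)=-r$. Indeed, the solitons with amplitude $N^{-2}$ and velocity $2N$ are bounded in $H^1$, and they keep amplitude $N^{-2}$ at frequency $N$ forever. We do not treat nonlinearities with a cubic term, nor the generalized KdV equation. The proof gives $\gamma=O(\log p)$ with a large constant, and we do not know whether the logarithms can be removed.

### 1.2. Brief description of the method

An almost conservation law loses a little on each unit time interval, and adding up these losses produces powers of $T$. We instead charge the losses to a bounded, almost monotone quantity. There are two steps.

*1. Almost monotonicity.* The interaction Morawetz functional [9, 16] is monotone for defocusing equations, but not in general. However, attraction is weak wherever the mass density is small. In mass coordinates, a concave envelope selects only such dilute points. This shows that averages of the functional over time intervals of length $\tau$ are nondecreasing up to $O(\tau^{-1/4})$, however far apart the intervals are.

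*2. Induction on frequency.* We apply this both to the density $|u|^2$ and to the density with a small part of its high frequencies removed. The difference controls the interactions at frequencies above $K$, apart from a set of times whose total contribution is bounded. The amplitude bounds obtained at lower frequencies then allow $\tau$ to be of size $e^{cK^\alpha}$.

Several ideas come from earlier work. The bilinear identity is that of Planchon and Vega [16]. Its use on unit frequency blocks, with the nonlinearity estimated by pairs of transversal waves, follows Ifrim and Tataru [13]. Replacing a virial weight by a convex function adapted to clusters is inspired by Graf's work on $N$-body scattering [12]. Envelopes in mass coordinates are familiar from sticky particle dynamics [7], and positivity of the mass-momentum tensor is central in [18]. A different exterior Morawetz estimate, for defocusing equations with a potential, is due to Soffer and Stewart [19].

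Section 2 sets up the notation and states a multilinear estimate. Section 3 contains the almost monotonicity and Section 4 the proof of Theorem 1.3. Theorems 1.1 and 1.2 are proved in Section 5, and the multilinear estimate in Section 6.

## 2. Preliminaries

Let $I=[0,T]$. Implicit constants depend only on $f$ and $A$, unless stated otherwise. For $n\in\mathbb Z$ put $\langle n\rangle=\max\{1,|n|\}$. The letters $K,M$ denote dyadic numbers $1,2,4,\dots$.

We use the standard local theory [8]: (NLS) is locally well-posed in $H^1$, with continuous dependence on compact intervals of existence, and Schwartz data give Schwartz solutions. Approximate $u_0$ in $H^1$, $H^s$ or $G^{\sigma_0,1}$ by functions with Fourier transform in $C_c^\infty$, and replace $A$ by $A+1$. The bounds of Theorems 1.1 and 1.2, and inequality (4.5) below, pass to the limit. We may therefore assume that $u\ne0$ is smooth in time with values in the Schwartz space.

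### 2.1. Frequency blocks

Fix $0\le\chi\in C_c^\infty(-1,1)$ with $\sum_n\chi(\xi-n)=1$. Set

$$
P_n=\chi(D-n),\qquad u_n=P_nu,\qquad a_M(t)=\sum_{\langle n\rangle\ge M}\|u_n(t)\|_\infty .
$$

By Bernstein's inequality and (1.1),

$$
\|u_n\|_\infty\lesssim\|u_n\|_2\lesssim\langle n\rangle^{-1},\qquad a_M\lesssim\sum_{\langle n\rangle\ge M}\|u_n\|_2\lesssim M^{-1/2}.\tag{2.1}
$$

Splitting the sum at $\langle n\rangle=b^{-2/3}$ gives

$$
\sup_{\langle n\rangle\ge K}\|u_n\|_\infty\le b\quad\Longrightarrow\quad a_K\lesssim b^{1/3}.\tag{2.2}
$$

The equation gives $\|\partial_t(e^{in^2t}u_n)\|_\infty\lesssim\langle n\rangle\|u_n\|_2+1\lesssim1$. Hence

$$
\big|\,\|u_n(t)\|_\infty-\|u_n(t')\|_\infty\big|\lesssim|t-t'|.\tag{2.3}
$$

Let $\kappa(x)=\frac2\pi(1+x^2)^{-2}$ and $\kappa_h=h^{-1}\kappa(\cdot/h)$. Then $\int\kappa=1$, $|\kappa''|\lesssim\kappa$ and $\kappa*\kappa\lesssim\kappa$.

**Lemma 2.1.** *There is $C_0\ge1$ such that, pointwise and for all $h\ge1$,*

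$$
\sum_n\kappa_h*|P_nv|^2\le C_0\,\kappa_h*|v|^2 .
$$

*Proof.* The symbols $b=\sum_n\pm\chi(\cdot-n)$ are uniformly bounded in $W^{2,\infty}$. Since $\|(1+x^2/h^2)v\|_2\sim\sum_{l\le2}h^{-l}\|\partial_\xi^l\widehat v\|_2$, the operators $b(D)$ are uniformly bounded for this norm. By duality and translation, they are uniformly bounded on $L^2(\kappa_h(x-y)dy)$. Now average over the signs. ∎

Define the symmetric quantity

$$
Q(v,w)=\iint\kappa(x-y)\,\big|v'(x)\overline{w(y)}+v(x)\overline{w'(y)}\big|^2dx\,dy .
$$

Its square root is a seminorm in each variable. Put

$$
q_n=Q(u_n,u)^{1/2},\qquad q_{n,n'}=Q(u_n,u_{n'})^{1/2},\qquad c_n=(\kappa*|u_n|^2)^{1/2}.
$$

We have $\|c_n\|_r\le\|u_n\|_r$ for $2\le r\le\infty$. Since $u_n$ is reproduced by convolution with a rapidly decreasing kernel,

$$
|u_n(x+y)|+\langle n\rangle^{-1}|\partial_xu_n(x+y)|\lesssim(1+y^2)\,c_n(x).\tag{2.4}
$$

**Lemma 2.2.**

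(a) *$\sum_{n'}q_{n,n'}^2\le C_0q_n^2$ and $\sum_nq_n^2\lesssim1$.*

(b) *If $|n-n'|\ge3$, then $\|c_nc_{n'}\|_2\lesssim|n-n'|^{-1}q_{n,n'}$.*

(c) *If $\widehat v$ is supported in an interval of length $O(1)$, then*

$$
\|\partial_x|v|^2\|_2^2\lesssim Q(v,v),\qquad\|v\|_\infty^6\lesssim\|v\|_2^2\,Q(v,v),\qquad\|v\|_8^8\lesssim\|v\|_2^4\,Q(v,v).
$$

*Proof.* For (a), apply Lemma 2.1 in one variable while the other is fixed, and note that $Q(u,u)\lesssim1$. For the rest, write

$$
Q(v,w)=\int\kappa(y)\,\|\partial_x(v(\cdot+y)\overline w)\|_2^2\,dy .
$$

The spectrum of $u_n(\cdot+y)\overline{u_{n'}}$ lies in $n-n'+[-2,2]$. Thus (b) follows from Plancherel's theorem and $\kappa*\kappa\lesssim\kappa$.

In (c), for fixed $x$, the function $y\mapsto\partial_x(v(x+y)\overline{v(x)})$ has spectrum in an interval of length $O(1)$. Its value at $y=0$ is therefore controlled by its $L^2(\kappa\,dy)$ norm, which gives the first bound. The other two follow from $\|\rho\|_\infty^3\lesssim\|\rho\|_1\|\rho'\|_2^2$ with $\rho=|v|^2$. ∎

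### 2.2. The interaction functional

For a function $z$, set

$$
\rho(z)=|z|^2,\qquad j(z)=2\operatorname{Im}(\bar zz_x),\qquad\Theta(z)=4|z_x|^2-\partial_x^2|z|^2 .
$$

If $iz_t+z_{xx}=F$, then

$$
\partial_t\rho+\partial_xj=S^0:=2\operatorname{Im}(\bar zF),\qquad\partial_tj+\partial_x\Theta=S^1:=2\operatorname{Re}(\bar Fz_x-\bar zF_x).\tag{2.5}
$$

When $F=Wz$ with $W$ real, $S^0=0$ and $S^1=-2W_x|z|^2$.

From now on $\rho,j,\Theta$ refer to $u$, and $\rho_n,j_n,\Theta_n,S_n^0,S_n^1$ refer to $u_n$. For $u$ itself, (2.5) becomes

$$
\rho_t+j_x=0,\qquad j_t+\partial_x(\Theta+\Pi(\rho))=0,
$$

where $\Pi(r)=\int_0^r2r'f'(r')\,dr'$. Note that $|\Pi(\rho)|\lesssim\rho^3$.

A *weight* is a nondecreasing function $m:[0,\infty)\to[0,\infty)$ of at most polynomial growth. Write $m_n=m(|n|)$ and define

$$
H_m=\sum_n\langle n\rangle m_n^2\|u_n\|_2^2,\qquad D_m=\sum_nm_n^2q_n^2,\qquad\mathcal D_K=\sum_{\langle n\rangle\ge K}q_n^2,
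$$

$$
R_m=\sum_nm_n^2\Big(\langle n\rangle\|S_n^0\|_1+\|S_n^1\|_1+\int|u|^6c_n^2\,dx\Big).
$$

Let $\psi(x)=\int_0^x\kappa$. For pairs $\mathbf a=(\rho_a,j_a)$ and $\mathbf b=(\rho_b,j_b)$, define the symmetric bilinear form

$$
\Phi(\mathbf a,\mathbf b)=\iint\psi(x-y)\big(j_a(x)\rho_b(y)-\rho_a(x)j_b(y)\big)dx\,dy .
$$

Finally, set $\mathbf u=(\rho,j)$ and $\mathbf z_m=\sum_nm_n^2(\rho_n,j_n)$.

**Lemma 2.3.** *For every weight $m$ and every interval $J=[t_0,t_1]\subset I$,*

$$
\frac d{dt}\Phi(\mathbf u,\mathbf z_m)=4D_m+O(R_m),\tag{2.6}
$$

$$
\sup_JH_m+\int_JD_m\lesssim H_m(t_0)+\int_JR_m.\tag{2.7}
$$

*If $m\le1$, then also*

$$
\frac d{dt}\Phi(\mathbf z_m,\mathbf z_m)\le4C_0D_m+CR_m.\tag{2.8}
$$

*Proof.* Let $v,w$ be two functions satisfying (2.5). The fluxes contribute to the derivative of $\Phi$ the term

$$
\iint\kappa(x-y)\big[\Theta(v)(x)\rho(w)(y)-2j(v)(x)j(w)(y)+\rho(v)(x)\Theta(w)(y)\big]dx\,dy=4Q(v,w).
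$$

To check this equality, integrate by parts to turn the two terms with second derivatives into $2\partial_x\rho(v)\,\partial_y\rho(w)$, and use $2\bar vv_x=\partial_x\rho(v)+ij(v)$.

The sources and the term $\Pi(\rho)$ contribute $O(R_m)$. This gives (2.6) and, with Lemma 2.2(a), also (2.8). Estimate (2.7) follows from (2.6), because $|H_m'|\le R_m$ and $|\Phi(\mathbf u,\mathbf z_m)|\lesssim H_m$. ∎

The error $R_m$ is controlled by the next lemma, which is proved in Section 6. Let $\Lambda=24p$ and

$$
\mathcal X^2=\sum_n\langle n\rangle^{-1/4}m(|n|+\Lambda)^2q_n^2,\qquad\mathcal Y_M^2=\sum_{\langle n\rangle\ge M}m(|n|+\Lambda M)^2q_n^2 .
$$

**Lemma 2.4.** *For every weight $m$, at each time, and with a constant independent of $m$,*

$$
R_m\lesssim\mathcal X^2+\mathcal X\sum_MM^{-1/8}a_M^{1/4}\,\mathcal Y_M.\tag{2.9}
$$

*Given $K'\ge1$, the sum may be restricted to $M\le K'$ if one adds to the right-hand side*

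$$
\mathcal Z=\sum\langle n_0\rangle m_{n_0}^2\prod_{i=0}^k\|u_{n_i}\|_2 .
$$

*This sum runs over odd $5\le k\le p$, over all signs, and over all tuples with $|n_1|\ge\dots\ge|n_k|$, $|n_2|>K'$ and $|n_0\pm n_1\pm\dots\pm n_k|\le k+1$.*

## 3. An almost monotone quantity

Let $\epsilon_0=1/(2C_0)$. For a weight $m\le1$, possibly zero, define

$$
\mathbf u^\flat=(\rho^\flat,j^\flat)=\mathbf u-\epsilon_0\mathbf z_m,\qquad\Phi_m(t)=\Phi(\mathbf u^\flat,\mathbf u^\flat).
$$

Then $|\Phi_m|\lesssim1$. We write $[\,\cdot\,]_J$ for the average over a time interval $J$.

**Proposition 3.1.** *Let $\tau\ge1$ and let $J\subset I$ be an interval with $|J|\le10\tau$. Let $J',J''\subset J$ be intervals of length at least $\tau$, with $J'$ to the left of $J''$. Then*

$$
[\Phi_m]_{J''}\ge[\Phi_m]_{J'}-C\tau^{-1/4}-C\int_JR_m .
$$

*Proof.* We may assume $\int_JR_m\le1$. Write $J=[t_-,t_+]$, $h=\tau^{1/4}$ and $\lambda=\tau^{3/4}$. With $\Theta^\flat=\Theta-\epsilon_0\sum m_n^2\Theta_n$, we have

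$$
\rho_t^\flat+j_x^\flat=S^0,\qquad j_t^\flat+\partial_x(\Theta^\flat+\Pi(\rho))=S^1,\qquad\|S^0\|_1+\|S^1\|_1\le R_m,
$$

where $S^i=-\epsilon_0\sum m_n^2S^i_n$.

**Step 1. An exactly conserved density.** Using the positive and negative parts of $S^0$, set

$$
\tilde\rho(t)=\rho^\flat(t)+\int_{t_-}^t(S^0)_-\,dt'+\int_t^{t_+}(S^0)_+\,dt' .
$$

Then $\tilde\rho_t+j^\flat_x=0$, $\tilde\rho\ge\rho^\flat$ and $\|\tilde\rho-\rho^\flat\|_1\le\int_JR_m$. Define

$$
\varrho=\kappa_h*\tilde\rho,\qquad\jmath=\kappa_h*j^\flat,\qquad\mathcal P=\kappa_h*(\Theta^\flat+\Pi(\rho))-\jmath^2/\varrho .
$$

Lemma 2.1 gives $\varrho\ge\frac12\kappa_h*\rho>0$. The total mass $\bar\zeta=\int\varrho\,dx\lesssim1$ does not depend on time.

**Step 2. The pressure $\mathcal P$ at dilute points.** For real $\nu$,

$$
4\big|z_x-\tfrac{i\nu}2z\big|^2=\Theta(z)+\partial_x^2\rho(z)-2\nu j(z)+\nu^2\rho(z).
$$

Applying Lemma 2.1 to $u_x-\frac{i\nu}2u$ and using $\tilde\rho\ge\rho^\flat$, we get

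$$
\kappa_h*\Theta^\flat+\kappa_h''*\rho^\flat-2\nu\jmath+\nu^2\varrho\ge0 .
$$

At a given point choose $\nu=\jmath/\varrho$. Since $|\kappa_h''|\lesssim h^{-2}\kappa_h$, Lemma 2.1 yields

$$
\mathcal P\ge-Ch^{-2}\kappa_h*\rho-C\kappa_h*\rho^3 .
$$

Call $x$ *dilute* at time $t$ if $\int_{x-r}^{x+r}\varrho\le4r/\lambda$ for all $r>0$. At such a point, $\kappa_h*\rho(x)\le4/\lambda$. Moreover, for $r\ge h$,

$$
\int_{x-r}^{x+r}\rho\lesssim\int_{x-2r}^{x+2r}\kappa_h*\rho\lesssim\frac r\lambda .
$$

The local Gagliardo–Nirenberg inequality and (1.1) then give $\rho\lesssim(r/\lambda)^{1/2}$ on $[x-r,x+r]$. Hence $\int_{x-r}^{x+r}\rho^3\lesssim(r/\lambda)^2$. Summing over $r=2^lh$, $l\ge0$, we find

$$
\kappa_h*\rho^3(x)\lesssim\sum_rh^3r^{-4}(r/\lambda)^2\lesssim h\lambda^{-2}.
$$

As $h^{-2}\lambda^{-1}=h\lambda^{-2}=\tau^{-5/4}$, we conclude that

$$
\mathcal P(t,x)\ge-C\tau^{-5/4}\quad\text{at dilute points.}\tag{3.1}
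$$

**Step 3. Mass coordinates.** For $0<\zeta<\bar\zeta$, define $X(t,\zeta)$ by $\int_{-\infty}^X\varrho\,dx=\zeta$. For $0\le\zeta\le\bar\zeta$, put

$$
Y(t,\zeta)=\int_0^\zeta X(t,\zeta')\,d\zeta',\qquad Z(t,\zeta)=\frac\zeta{\bar\zeta}\,Y(t,\bar\zeta)-Y(t,\zeta).
$$

These are finite because $\varrho=O(|x|^{-4})$. The function $Z$ is concave in $\zeta$ and vanishes at both endpoints. An integration by parts gives

$$
\iint|x-y|\varrho(x)\varrho(y)\,dx\,dy=2\int_0^{\bar\zeta}(2\zeta-\bar\zeta)X\,d\zeta=4\int_0^{\bar\zeta}Z\,d\zeta.\tag{3.2}
$$

From $\varrho_t+\jmath_x=0$ and $Y=\int_{-\infty}^Xx\varrho\,dx$, we obtain $X_t=(\jmath/\varrho)(t,X)$ and $Y_t=\int_{-\infty}^X\jmath\,dx$. Differentiating once more,

$$
Y_{tt}=-\mathcal P(t,X)+\int_{-\infty}^X\kappa_h*S^1\,dx,\qquad Y_{tt}(t,\bar\zeta)=\int S^1dx .
$$

Therefore

$$
Z_{tt}\ge\mathcal P(t,X)-2R_m(t),\qquad0<\zeta<\bar\zeta.\tag{3.3}
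$$

**Step 4. The concave envelope.** Let $Z^*(t,\cdot)$ be the least concave majorant of $Z(t,\zeta)+\lambda\zeta^2/2$ on $[0,\bar\zeta]$. It is continuous in $t$. Since $Z$ is concave,

$$
Z\le Z^*\le Z+\lambda\bar\zeta^2/2.\tag{3.4}
$$

Fix $t_0$ and an interior $\zeta$. A supporting line of $Z^*(t_0,\cdot)$ at $\zeta$ touches $Z(t_0,\cdot)+\lambda(\cdot)^2/2$ at points $\zeta_1\le\zeta\le\zeta_2$, which may coincide. Write $\zeta=\theta_1\zeta_1+\theta_2\zeta_2$ as a convex combination. Then

$$
t\longmapsto\sum_{i=1,2}\theta_i\big(Z(t,\zeta_i)+\lambda\zeta_i^2/2\big)\tag{3.5}
$$

is a $C^2$ function which lies below $Z^*(t,\zeta)$ and equals it at $t_0$.

If $\zeta_i$ is an endpoint, then $Z(t,\zeta_i)=0$ for all $t$. If $\zeta_i$ is interior, tangency gives, at time $t_0$ and for all $\zeta'$,

$$
\frac\lambda2(\zeta'-\zeta_i)^2\le\int_{\zeta_i}^{\zeta'}\big(X(\zeta'')-X(\zeta_i)\big)d\zeta''\le|\zeta'-\zeta_i|\,|X(\zeta')-X(\zeta_i)| .
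$$

Thus $|\zeta'-\zeta_i|\le\frac2\lambda|X(\zeta')-X(\zeta_i)|$, so the point $X(t_0,\zeta_i)$ is dilute. By (3.1) and (3.3), the second derivative of (3.5) at $t_0$ is at least $-C\tau^{-5/4}-2R_m(t_0)$.

Let $\Gamma''=C\tau^{-5/4}+2R_m$ with $\Gamma'(t_-)=0$. At every time, $Z^*(\cdot,\zeta)+\Gamma$ is touched from below by a $C^2$ function whose second derivative is nonnegative at that time. Such a function is convex. Otherwise, after adding a small multiple of $t^2$ and subtracting an affine function, it would have an interior maximum, which is impossible.

**Step 5. Conclusion.** Let $\Psi(x)=\int_0^x\psi=|x|/2+O(1)$ and

$$
G(t)=\iint\Psi(x-y)\tilde\rho(x)\tilde\rho(y)\,dx\,dy .
$$

Step 1 gives $G'=\Phi_m+O(\int_JR_m)$. Replacing $\tilde\rho$ by $\varrho$ changes $G$ by $O(h)$, so (3.2) and (3.4) give

$$
G=2\int_0^{\bar\zeta}Z^*\,d\zeta+O(\lambda).
$$

Hence $G+2\bar\zeta\,\Gamma$ is within $O(\lambda)$ of a convex function of $t$. Compare the slopes of this convex function on $J'$ and $J''$. The result follows, because $\lambda/\tau=\tau^{-1/4}$ and $0\le\Gamma'\lesssim\tau^{-1/4}+\int_JR_m$. ∎

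We now add up this information over the whole of $I$. Given $\tau\ge1$, divide $I$ into $\max\{1,\lfloor T/\tau\rfloor\}$ consecutive intervals $J_i$ of equal length $\tau'$. Note that $1\le\tau'\le2\tau$.

**Corollary 3.2.** *There are $C_2=C_2(f,A)$ and numbers $\mu_i\ge0$ with $\sum_i\mu_i\le C_2$ such that, for every weight $m\le1$ and every $i$,*

$$
\int_{J_i}D_m\le C_2\Big(\mu_i+\tau^{-1/4}+\sum_{|i'-i|\le1}\int_{J_{i'}}R_m\Big).\tag{3.6}
$$

*Proof.* For the first and last intervals take $\mu_i=1$, and use (2.7) and $H_m\lesssim1$. If there are other intervals, then $\tau'\ge\tau$. Let $\varphi_i=[\Phi_0]_{J_i}$, where $\Phi_0=\Phi(\mathbf u,\mathbf u)$ corresponds to the zero weight. We claim that

$$
\varphi_{i'}\ge\varphi_i-C\tau^{-1/4}\qquad\text{for all }i'>i.\tag{3.7}
$$

Starting with $J_i$ and moving right, place adjacent intervals of lengths $\tau',2\tau',\dots,2^l\tau'$. Do the same starting with $J_{i'}$ and moving left. Take $l$ maximal so that the two chains do not overlap. The gap between them is then shorter than $2^{l+2}\tau'$. Proposition 3.1, with $m=0$, applies to each consecutive pair of intervals. The errors add up to at most $C\sum_{l\ge0}(2^l\tau')^{-1/4}$, which proves (3.7).

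Put $\varphi_i^*=\max_{i'\le i}\varphi_{i'}$ and, for interior $i$, $\mu_i=\varphi^*_{i+1}-\varphi^*_{i-1}$. The sequence $\varphi_i^*$ is bounded and nondecreasing, so $\sum\mu_i\lesssim1$. By (3.7),

$$
\varphi_{i+1}-\varphi_{i-1}\le\mu_i+C\tau^{-1/4}.
$$

Now consider

$$
\Delta=\Phi_0-\Phi_m=2\epsilon_0\Phi(\mathbf u,\mathbf z_m)-\epsilon_0^2\Phi(\mathbf z_m,\mathbf z_m).
$$

By (2.6) and (2.8), $\Delta'\ge6\epsilon_0D_m-CR_m$. Also $[\Delta]_{J_{i+1}}-[\Delta]_{J_{i-1}}=\int\omega\Delta'$, where $0\le\omega\le1$ is supported in $J_{i-1}\cup J_i\cup J_{i+1}$ and equals $1$ on $J_i$. Therefore

$$
6\epsilon_0\int_{J_i}D_m\le(\varphi_{i+1}-\varphi_{i-1})-\big([\Phi_m]_{J_{i+1}}-[\Phi_m]_{J_{i-1}}\big)+C\int\omega R_m .
$$

Proposition 3.1, applied to the middle term, gives (3.6). ∎

## 4. Asymptotic smoothing

Let $\delta=1/240$. Define $\alpha\in(0,1)$ by $(1+\Lambda)^\alpha=1+\delta$, and set $\gamma=2/\alpha$. By concavity,

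$$
(r+\Lambda y)^\alpha-r^\alpha\le\delta y^\alpha\qquad\text{for }r\ge y\ge0.\tag{4.1}
$$

**Proposition 4.1.** *There are constants $K_0,C_1,C_*\ge1$, depending only on $f$ and $A$, with the following property. Let $g(r)=(1+r/K_0)^\alpha$. For every dyadic $K$ there is a measurable set $B_K\subset I$ such that*

$$
\int_{B_K}\mathcal D_K\le C_*,\qquad a_K\le C_1e^{-g(K)}\quad\text{on }I\setminus B_K.\tag{4.2}
$$

*Moreover,*

$$
\int_I\mathcal D_K\lesssim1+Te^{-g(K)}.\tag{4.3}
$$

*Proof.* Set $C_*=8C_2^2$ and $\eta=1/(312C_2)$. We will choose $C_1$ large, and then $K_0$. Until the last line, the constants denoted by $C$ and $\lesssim$ do not depend on these two choices.

For $K\le K_0$ we have $g(K)\le2$ and $a_K+\mathcal D_K\lesssim1$, so we may take $B_K=\emptyset$. Let $K>K_0$, and assume (4.2) for all $M<K$. We use the weight

$$
m(r)=\exp\big(60\,[g(\min\{r,K\})-g(K)]\big).
$$

It satisfies $m\le1$, and $m(r)=1$ for $r\ge K$. In particular, $\mathcal D_K\le D_m$.

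**Step 1. Estimate of $R_m$.** Suppose $\langle n\rangle\ge M$. Applying (4.1) with $r=K_0+|n|$ and $y=K_0+M-1$ gives

$$
m(|n|+\Lambda M)\le e^{g(M)/4}m_n .
$$

We can now bound each term in (2.9).

- If $M<K$ and $t\notin B_M$, the induction hypothesis gives $a_M^{1/4}\mathcal Y_M\le C_1^{1/4}D_m^{1/2}$.
- If $M<K$ and $t\in B_M$, then $a_M^{1/4}\mathcal Y_M\lesssim\mathcal D_M^{1/2}$, because $m\le1$.
- If $M\ge K$, then $a_M^{1/4}\mathcal Y_M\lesssim D_m^{1/2}$, because $m=1$ in this range.

Splitting the sum defining $\mathcal X$ at $|n|=K_0$, we also get

$$
\mathcal X^2\lesssim K_0^{-1/4}D_m+e^{-120g(K)}.
$$

Let $E=\sum_{M<K}M^{-1/8}\mathbf 1_{B_M}\mathcal D_M$. By the induction hypothesis, $\int_IE\le13C_*$. Lemma 2.4 and the Cauchy–Schwarz inequality give

$$
R_m\le C\mathcal X^2+C\mathcal X\big(C_1^{1/4}D_m^{1/2}+E^{1/2}\big)\le\eta(D_m+E)+CC_1^{1/2}\mathcal X^2 .
$$

If $K_0$ is large in terms of $C_1$, it follows that

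$$
R_m\le2\eta D_m+\eta E+CC_1^{1/2}e^{-120g(K)}.\tag{4.4}
$$

**Step 2. The exceptional set.** Apply Corollary 3.2 with $\tau=e^{84g(K)}$. Write $d_i=\int_{J_i}D_m$ and $e_i=\int_{J_i}E$. By (4.4), with $\beta=CC_1^{1/2}e^{-21g(K)}$,

$$
d_i\le C_2\mu_i+\frac\beta2+\sum_{|i'-i|\le1}\Big(\frac{d_{i'}}6+C_2\eta\,e_{i'}\Big).
$$

Since the sum has at most three terms, we deduce

$$
(d_i-\beta)_+\le C_2\mu_i+\sum_{|i'-i|\le1}\Big(\frac{(d_{i'}-\beta)_+}6+C_2\eta\,e_{i'}\Big).
$$

Summing over $i$ and absorbing, we obtain

$$
\sum_i(d_i-\beta)_+\le2C_2^2+78C_2\eta\,C_*=\frac{C_*}2 .
$$

Let $B_K$ be the union of those $J_i$ for which $d_i>2\beta$. Then

$$
\int_{B_K}\mathcal D_K\le2\sum_i(d_i-\beta)_+\le C_* .
$$

**Step 3. The amplitude.** Suppose $d_i\le2\beta$ and $|n|\ge K$. Lemma 2.2(a) and (c) give $\int_{J_i}\|u_n\|_\infty^6\,dt\lesssim\beta$. By (2.1), (2.3) and $|J_i|\ge1$, this implies $\sup_{J_i}\|u_n\|_\infty^7\lesssim\beta$. Then (2.2) gives, on $J_i$,

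$$
a_K\le C\beta^{1/21}\le CC_1^{1/42}e^{-g(K)}\le C_1e^{-g(K)},
$$

provided $C_1$ is large. This closes the induction.

Finally, there are at most $T$ intervals $J_i$. Hence $\int_I\mathcal D_K\le C_*+2\beta T$, which gives (4.3). ∎

*Proof of Theorem 1.3.* Put $\varepsilon_K=C_1e^{-g(K)}$ and $\nu_K=(a_K-\varepsilon_K)_+$. Lemma 2.2 and (2.2) give $a_K^{18}\lesssim\mathcal D_K$. Since $\nu_K$ vanishes outside $B_K$,

$$
\int_0^T\nu_K^{18}\,dt\lesssim1.\tag{4.5}
$$

By (2.1), $a_K$ is continuous with respect to the $H^1$ norm. So (4.5) extends to all $H^1$ solutions satisfying (1.1), and we may let $T\to\infty$. Define

$$
u_{\rm reg}=\sum_K\min\Big\{1,\frac{\varepsilon_K}{a_K}\Big\}\sum_{K\le\langle n\rangle<2K}u_n .
$$

Bernstein's inequality gives

$$
\|\partial_x^lu_{\rm reg}\|_\infty\le\sum_K(CK)^l\varepsilon_K\le C^{l+1}(l!)^{1/\alpha}.
$$

The remainder satisfies $\|u_{\rm rem}\|_\infty\le\sum_K\nu_K$. From $\nu_K\lesssim K^{-1/2}$ and (4.5) we get $\|\nu_K\|_{L^{36}}\lesssim K^{-1/4}$, which is summable in $K$.

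Each $\nu_K$ is uniformly continuous by (2.1) and (2.3), so (4.5) forces $\nu_K(t)\to0$ as $t\to\infty$. Dominated convergence gives $\sum_K\nu_K(t)\to0$. ∎

## 5. Evolution of the radius of analyticity and of Sobolev norms

Let $K_*\ge\max\{K_0,2\Lambda\}$ be a large constant, independent of $T$. Take $K$ dyadic with

$$
K_*[\log(2+T)]^{1/\alpha}\le K<2K_*[\log(2+T)]^{1/\alpha}.
$$

By (4.3), and uniformly in $K_*$,

$$
\int_I\mathcal D_K\lesssim1.\tag{5.1}
$$

We use weights of the form $m=w\,\mathbf 1_{[2\Lambda K,\infty)}$, where $w$ is a weight that is positive on $(0,\infty)$. If $\langle n\rangle\ge M$ and $m(|n|+\Lambda M)\ne0$, then $|n|\ge K$, as one sees by treating $M\le K$ and $M>K$ separately. Hence, with

$$
\omega_M=\sup_{r\ge\max\{M,K\}}\frac{w(r+\Lambda M)}{w(r)},
$$

we have

$$
\mathcal Y_M^2\le\omega_M^2\big(D_m+w(2\Lambda K)^2\,\mathcal D_K\big),\qquad\mathcal X\le K^{-1/8}\mathcal Y_1.\tag{5.2}
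$$

*Proof of Theorem 1.2.* Here constants may depend on $s$. Take $w(r)=(r/K)^{s-1/2}$. Then $\omega_M\lesssim1$ and $w(2\Lambda K)\lesssim1$. Lemma 2.4 and (5.2) give

$$
R_m\lesssim K^{-1/8}(D_m+\mathcal D_K).
$$

For $K_*$ large, (2.7) and (5.1) yield $\sup_IH_m\lesssim H_m(0)+1$. Multiply by $K^{2s-1}$, and use (1.1) for the frequencies below $2\Lambda K$. We obtain

$$
\sup_I\|u\|_{H^s}^2\lesssim\|u_0\|_{H^s}^2+K^{2s-1},
$$

which implies the theorem. ∎

*Proof of Theorem 1.1.* Fix a truncation parameter $L\ge K^2$, write $\bar r=\min\{r,L\}$, and set

$$
\phi(r)=(\bar r/K)^\alpha+\bar r/K^2,\qquad w(r)=\frac rK\,e^{\phi(r)}.
$$

The estimates below are uniform in $L$. We have $w(2\Lambda K)\lesssim1$, and $\phi(r)\le2r/K$ for $r\ge K$. Since $u_0\in G^{\sigma_0,1}$, we can make $H_m(0)$ as small as we wish by enlarging $K_*$.

Suppose that $H_m\le1$ on $[0,t_1]$. On this interval, the Cauchy–Schwarz inequality and (2.1) give

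$$
\sum_ne^{\phi(|n|)}\|u_n\|_2\lesssim1+H_m^{1/2}\Big(\sum_{|n|\ge K}K^2|n|^{-3}\Big)^{1/2}\lesssim1.\tag{5.3}
$$

We apply Lemma 2.4 with $K'=K^2$. For $M\le K^2$, (5.3) gives $a_M\lesssim e^{-(M/K)^\alpha}$, while (4.1) gives $\omega_M\lesssim e^{\delta(M/K)^\alpha}$. Thus $a_M^{1/4}\omega_M\lesssim1$, and (5.2) yields

$$
R_m\lesssim K^{-1/8}(D_m+\mathcal D_K)+\mathcal Z .
$$

To estimate $\mathcal Z$, consider a tuple in its definition and write $r_i=|n_i|$. We claim that

$$
\phi(r_0)\le\sum_{i=1}^k\phi(r_i)-\tfrac12K^\alpha+C.\tag{5.4}
$$

If $r_1\ge L$, this holds because $\phi(r_0)\le\phi(r_1)$ and $\phi(r_2)\ge K^\alpha$. If $r_1<L$, none of $r_1,\dots,r_k$ is truncated. For the linear part of $\phi$, use $r_0\le r_1+\dots+r_k+k+1$. For the other part, use $r_0\le r_1+\Lambda r_2$ and (4.1), which give

$$
(r_0/K)^\alpha\le(r_1/K)^\alpha+\delta(r_2/K)^\alpha .
$$

Since $(r_2/K)^\alpha\ge K^\alpha$, (5.4) follows.

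We also have $\langle n_0\rangle\lesssim r_1$ and $r_1\ge2\Lambda K$. Therefore

$$
\langle n_0\rangle^{1/2}m_{n_0}\lesssim e^{-K^\alpha/2}\,\langle n_1\rangle^{1/2}m_{n_1}\prod_{i\ge2}e^{\phi(r_i)}.
$$

Young's convolution inequality on $\mathbb Z$ and (5.3) now give $\mathcal Z\lesssim e^{-K^\alpha/2}$.

Insert these bounds in (2.7), absorb $\int D_m$, and use (5.1). For $K_*$ large,

$$
\sup_{[0,t_1]}H_m\le C\big(H_m(0)+K^{-1/8}+Te^{-K^\alpha/2}\big)\le\tfrac12 .
$$

By continuity, $H_m\le1$ on all of $I$. Let $L\to\infty$ and set $\sigma=K^{-2}$. Using (1.1) for $|n|\le K^2$, we conclude that

$$
\|u(t)\|_{G^{\sigma,1}}^2\lesssim1+\sum_{|n|>K^2}\frac{|n|^3}{K^2}\,e^{2|n|/K^2}\|u_n(t)\|_2^2\lesssim1,\qquad t\in I.
$$

Since $\sigma\ge(2K_*)^{-2}[\log(2+T)]^{-\gamma}$, the theorem is proved. ∎

## 6. Proof of the multilinear estimate

This section proves Lemma 2.4. For each $n$, let $v=\sum_{|n'-n|\le\Lambda}u_{n'}$. Split the right-hand side of the equation for $u_n$ as

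$$
P_n\big(f(|u|^2)u\big)=P_n\big(f(|v|^2)v\big)+F_n^{\rm tr}.
$$

The sources (2.5) are real-linear in $F$, so the two parts can be treated separately.

### 6.1. Nearby frequencies and the pressure term

Let $\tilde q_n^2=\sum_{|n'-n|\le\Lambda}q_{n'}^2$. By Lemma 2.2 and (2.1),

$$
\|\partial_x|v|^2\|_2\lesssim\tilde q_n,\qquad\|v\|_8^4\lesssim\langle n\rangle^{-2}\tilde q_n.\tag{6.1}
$$

Put $W=f(|v|^2)$. Since $f'(0)=0$, we have $\|W_x\|_{4/3}\lesssim\|v\|_8^2\,\tilde q_n$.

As $P_nv=u_n$, we can write $P_n(Wv)=Wu_n+G$, where

$$
G(x)=\int k_n(y)\big(W(x-y)-W(x)\big)v(x-y)\,dy
$$

and $k_n$ is the kernel of $P_n$. Thus $\|G\|_{8/7}\lesssim\|W_x\|_{4/3}\|v\|_8$. The spectrum of $G$ lies within $O(1)$ of $n$, so one derivative of $G$ costs a factor $\langle n\rangle$.

The term $Wu_n$ contributes $0$ to $S^0_n$ and $-2W_x|u_n|^2$ to $S_n^1$. By Hölder's inequality and (6.1), the total contribution of $P_n(Wv)$ to $\langle n\rangle\|S_n^0\|_1+\|S_n^1\|_1$ is

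$$
\lesssim\langle n\rangle\|W_x\|_{4/3}\|v\|_8^2\lesssim\langle n\rangle^{-1}\tilde q_n^2 .
$$

For the pressure term, write $u=v+w_1+w_2$, where $w_1$ collects the blocks with $|n'-n|>\max\{\Lambda,\langle n\rangle/2\}$. Lemma 2.2(a), (b) and (2.1) give

$$
\|w_1c_n\|_2\lesssim\langle n\rangle^{-1/2}q_n,\qquad\|w_2c_n\|_2\lesssim q_n,\qquad\|w_1\|_\infty\lesssim1,\qquad\|w_2\|_\infty\lesssim\langle n\rangle^{-1/2}.
$$

Also $\int|v|^6c_n^2\lesssim\|v\|_8^8$. Hence $\int|u|^6c_n^2\lesssim\langle n\rangle^{-1}\tilde q_n^2$.

Multiplying by $m_n^2$ and summing over $n$, we see that the terms of this subsection contribute $O(\mathcal X^2)$.

### 6.2. Transversal interactions

The function $F_{n_0}^{\rm tr}$ is a linear combination of terms $P_{n_0}(u_{n_1}\overline{u_{n_2}}\cdots u_{n_k})$, with $k$ odd, $5\le k\le p$, and $|n_i-n_0|>\Lambda$ for some $i$. By (2.4), the contribution of these terms to $R_m$ is bounded by a constant times

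$$
\sum\langle n_0\rangle m_{n_0}^2\int c_{n_0}c_{n_1}\cdots c_{n_k}\,dx.\tag{6.2}
$$

Relabel the inputs so that $|n_1|\ge\dots\ge|n_k|$. The tuples in (6.2) then have diameter $d>\Lambda$ and satisfy

$$
\Big|\sum_{i=0}^k\epsilon_in_i\Big|\le k+1,\qquad\epsilon_i=\pm1,\qquad\sum_{i=0}^k\epsilon_i=0.\tag{6.3}
$$

There are finitely many choices of $k$ and of the signs, and we fix one.

For each tuple we will select two distinct indices $a,b\ge2$, called *partners*. The remaining $k-3\ge2$ indices in $\{2,\dots,k\}$ are called *spectators*. Provided both distances below are at least $3$, Lemma 2.2(b) gives

$$
\int c_{n_0}\cdots c_{n_k}\lesssim\frac{q_{n_0,n_a}}{|n_0-n_a|}\,\frac{q_{n_1,n_b}}{|n_1-n_b|}\prod_{\text{spectators}}\|u_{n_e}\|_\infty.\tag{6.4}
$$

We will also assign to each tuple a dyadic $M\le\langle n_2\rangle$ with $|n_0|\le|n_1|+\Lambda M$. Then $m_{n_0}\le m(|n_1|+\Lambda M)$ and $\langle n_1\rangle\ge M$. Set

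$$
x(n_0,n_a)=\langle n_0\rangle^{-1/8}m_{n_0}q_{n_0,n_a},\qquad y(n_1,n_b)=\mathbf 1_{\langle n_1\rangle\ge M}\,m(|n_1|+\Lambda M)\,q_{n_1,n_b}.
$$

By Lemma 2.2(a), $\|x\|_{\ell^2}\lesssim\mathcal X$ and $\|y\|_{\ell^2}\lesssim\mathcal Y_M$.

Suppose that the spectators are fixed and that each partner ranges over at most $\nu$ values. Then

$$
\sum_{n_0,n_1,n_a,n_b}x(n_0,n_a)\,y(n_1,n_b)\lesssim\nu\,\mathcal X\mathcal Y_M.\tag{6.5}
$$

Indeed, for fixed partners, (6.3) makes $n_0$ and $n_1$ determine each other up to $O(1)$ choices. Apply Cauchy–Schwarz first in $n_0$, and then in $n_a$ and $n_b$.

Write $N=\langle n_0\rangle$. We distinguish two cases.

**Case 1.** $\langle n_{k-1}\rangle\le N/(12k)$.

Here $N\ge12k$, and (6.3) gives $|n_1|\ge N/(2k)$. Take $a=k$ and $b=k-1$. Both distances in (6.4) are then at least $N/(3k)\ge4$.

Let $M$ and $M'$ be the largest dyadic numbers not exceeding $\min\{N,\langle n_2\rangle\}$ and $\langle n_{k-1}\rangle$, respectively. Then $M'\le M\le N$, and (6.3) gives $|n_0|\le|n_1|+4kM$. Each partner takes $O(M')$ values.

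The indices $2$ and $3$ are spectators, with $\langle n_2\rangle\ge M$ and $\langle n_3\rangle\ge M'$. The sum over the spectators is therefore $\lesssim a_Ma_{M'}\lesssim a_M(M')^{-1/2}$. Since $N\cdot N^{-2}\cdot N^{1/8}\le M^{-7/8}$, (6.4) and (6.5) bound the contribution of a given $M$ by

$$
\sum_{M'\le M}(M')^{1/2}M^{-7/8}a_M\,\mathcal X\mathcal Y_M\lesssim M^{-3/8}a_M\,\mathcal X\mathcal Y_M .
$$

**Case 2.** $\langle n_{k-1}\rangle>N/(12k)$.

Let $M$ be the largest dyadic number not exceeding $\max\{1,N/(12k)\}$. Then $M\le N\le24kM$, and $\langle n_i\rangle\ge M$ for $1\le i\le k-1$.

Let $r=d/(8k)\ge3$. We claim that partners can be chosen with $|n_0-n_a|\ge r$ and $|n_1-n_b|\ge r$. For $l=0,1$, let

$$
E_l=\{i\ge2:\ |n_i-n_l|\ge r\}.
$$

If no choice exists, then either one of $E_0,E_1$ is empty, or both equal the same singleton. In either situation, all entries of the tuple but at most one lie within $2r$ of a single point. By (6.3), the remaining entry lies within $2kr+k+1$ of that point. Thus $d\le d/2+2k+2$, which contradicts $d>24k$. This proves the claim.

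Fix the indices $a,b$ and a dyadic $L$ with $L\le d<2L$. Some spectator $e$ has $e\le k-1$, so that $\langle n_e\rangle\ge M$. Given $n_e$, each partner takes $O(L)$ values. For a second spectator $e'$, (2.1) gives

$$
\sum_{|n_{e'}-n_e|<2L}\|u_{n_{e'}}\|_\infty\lesssim\min\{1,L/M\}.
$$

By (6.4) and (6.5), the contribution of a given $M$ is at most a constant times

$$
\sum_LM^{9/8}L^{-2}\cdot L\cdot\min\{1,L/M\}\,a_M\,\mathcal X\mathcal Y_M\lesssim M^{1/8}\log(2M)\,a_M\,\mathcal X\mathcal Y_M .
$$

Since $a_M\lesssim M^{-3/8}a_M^{1/4}$, the bounds in both cases are $\lesssim M^{-1/8}a_M^{1/4}\mathcal X\mathcal Y_M$. This proves (2.9).

Finally, tuples with $|n_2|\le K'$ only produce values $M\le K'$. For the other tuples, put $c_{n_0}$ and $c_{n_1}$ in $L^2$ and the remaining factors in $L^\infty$. Their contribution to (6.2) is then $O(\mathcal Z)$. This completes the proof of Lemma 2.4. ∎
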